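\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}

\title{2-opt for the Euclidean Traveling Salesman Problem\\ is PLS-Complete in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that finding a 2-optimal tour for a set of points in three-dimensional Euclidean space is PLS-complete. Hence, unless every problem in PLS can be solved in polynomial time, no algorithm finds such a tour in polynomial time, whether or not it uses local search. The same follows for the $k$-opt neighborhood for every $k\ge2$, in every dimension $d\ge3$, and for the metric and the general Traveling Salesman Problem. Earlier PLS-completeness proofs for $k$-opt need a large constant $k$ and freely chosen edge weights. Our reduction first forces the global shape of every 2-optimal tour. It then encodes a circuit in exponentially small displacements of the points.
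\end{abstract}

\tableofcontents

\section{Introduction}

A local-search algorithm improves a solution by small changes until none of them helps. There are two ways in which this can be hard. First, the algorithm may be slow. A problem has the \emph{all-exp property} if, from suitable initial solutions, all improving sequences to a local optimum are exponentially long. Second, local optima may be hard to find by any method. This is captured by completeness for the class PLS of Johnson, Papadimitriou, and Yannakakis~\cite{JPY}. The first kind of hardness is no evidence for the second. For example, $(2,2,5)$-Maximum Constraint Assignment has the all-exp property, although dynamic programming finds even a global optimum in polynomial time~\cite{HHHcsp}.

For the Traveling Salesman Problem (TSP) with the $k$-opt neighborhood, in which a move exchanges at most $k$ edges, the first question has been answered. Heimann, Hoang, and Hougardy established the all-exp property for $k\ge5$~\cite{HHH24}, then for $k\in\{3,4\}$~\cite{HHHsoda}, and recently for $k=2$~\cite{HHH26}. On the second question, Krentel~\cite{Kre} showed PLS-completeness for a very large constant~$k$. A gap in his proof was pointed out in~\cite{HHH24}, where PLS-completeness is proved for $k\ge17$. Papadimitriou~\cite{Pap} proved it for a variant of the Lin--Kernighan neighborhood. To our knowledge, no such result has been published for $k=2$ or $k=3$, although the question goes back to~\cite{JPY}.

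All these constructions choose every edge weight freely, whereas the heuristics are mostly applied to geometric instances. Englert, R\"oglin, and V\"ocking~\cite{ERV} constructed exponentially long 2-opt sequences in the Euclidean plane. They list two open problems: whether computing a 2-optimal tour is PLS-complete, and whether Krentel's construction can be embedded into the Euclidean metric. We show that hardness holds under both restrictions at once, already in three dimensions.

\begin{theorem}\label{thm:main}
The Euclidean TSP in $\mathbb R^3$ with the 2-opt neighborhood is PLS-complete.
\end{theorem}

Our reduction decodes every 2-optimal tour, so it applies unchanged to larger neighborhoods.

\begin{corollary}\label{cor:main}
For every fixed $k\ge2$, the TSP with the $k$-opt neighborhood is PLS-complete on Euclidean instances of any fixed dimension $d\ge3$, on metric instances, and on general instances. On each of these classes, finding a local optimum is PLS-hard for every neighborhood that contains all 2-opt moves.
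\end{corollary}

We do not settle the case $d=2$, which is the only nontrivial dimension left. We also do not claim that the reduction is tight in the sense of Sch\"affer and Yannakakis~\cite{SY}.

\paragraph{Overview of the construction.}
An all-exp proof has to control only the tours reachable from one initial tour. Here we have to control all 2-optimal tours, and we cannot exclude an edge by giving it a large weight. We therefore place all gadgets along a line and join them by long, densely sampled convex arcs, each in its own half-plane through that line. A sweep from the outside inwards shows that every 2-optimal tour follows all arcs.

This has two consequences for the computation. First, information travels only along long chains of points. A chain of bits with decreasing weights transmits a value, but it also resists every change of that value. We build chains, called \emph{cables}, that enforce an implication with a large weight and yet can be switched on and off by an arbitrarily weak signal. Second, a 2-opt move at a gadget reverses a part of the tour, which may make moves at other gadgets infeasible. Each of our gadgets therefore changes its state in two moves whose reversals cancel. We arrange that the intermediate state can always be left with a gain, and that at least one gadget can leave it feasibly.

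The logic is related to the lockable circuits of Skopalik and V\"ocking~\cite{SV} and to the lexicographic constructions of Scheder and Tantow~\cite{ST}: rewards of rapidly decreasing size lock the variables that justify them, and a larger reward resets the smaller ones. The fact that a 2-optimal tour has no two long, nearby edges of the same direction is central in the work of Chandra, Karloff, and Tovey~\cite{CKT}. Lemma~\ref{lem:untwist} is an elementary fact on transitions of Euler tours, a topic going back to Kotzig~\cite{Kot}. The only hardness result that we use is Theorem~\ref{thm:flip}.

\paragraph{Outline.}
Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:net} proves hardness for an intermediate problem without geometry. Section~\ref{sec:skel} constructs the arcs and characterizes the 2-optimal tours. Section~\ref{sec:final} combines the two parts. Lowercase letters are reused from one section to the next.

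\section{Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\dots,n\}$. The indicator of a statement $A$ is $[A]$. For $x\in\{0,1\}^n$, the vector $x[i\mapsto\beta]$ is obtained by setting the $i$-th bit to $\beta$.

\subsection{Local-search problems}

A local-search problem is in PLS if one can, in polynomial time, produce a solution, evaluate the integer objective of a solution, and find a better neighbor if there is one. A \emph{PLS-reduction} maps instances forwards and solutions backwards in polynomial time, such that local optima are mapped to local optima. In a minimization problem, the \emph{gain} of a move is the decrease of the objective, and the move is \emph{improving} if its gain is positive.

An instance of \textsc{Flip} is a Boolean circuit computing $f\colon\{0,1\}^n\to\{0,1\}^m$. We read $f(x)$ as a binary number with leading bit $f_1(x)$. A vector $x$ is a local optimum if no change of a single bit increases $f$.

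\begin{theorem}[\cite{JPY}]\label{thm:flip}
\textsc{Flip} is PLS-complete.
\end{theorem}

We fix such a circuit with $n\ge2$, and ``polynomial'' refers to its size. A real number is \emph{moderate} if its absolute value lies between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. We use the standard fact that a nonzero algebraic number of bounded degree, whose minimal polynomial has coefficients of polynomial bit length, is moderate.

\subsection{Euclidean TSP with the 2-opt neighborhood}

An instance is a finite subset of $\mathbb Z^d$, and the edge $ab$ has the Euclidean length $|ab|$. Give a tour either of its two directions. Replacing two of its edges $a\to b$ and $c\to d$ by $ac$ and $bd$ yields a tour again, and these are exactly the 2-opt moves. So the tour is \emph{2-optimal} if and only if
\begin{equation}\label{eq:2opt}
|ab|+|cd|\le|ac|+|bd|\qquad\text{for all distinct tour edges }a\to b,\ c\to d.
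\end{equation}
Two edges that cross transversally violate~\eqref{eq:2opt}.

The \emph{defect} of $y,z$ at $q$ is $\dfc(y,q,z)=|qy|+|qz|-|yz|$. If $\varphi$ is the angle at $q$, the law of cosines gives
\begin{equation}\label{eq:defect}
\dfc(y,q,z)\ge\tfrac12\min\{|qy|,|qz|\}\,(1+\cos\varphi).
\end{equation}
If two tour edges leave points within distance $\eta$ of $q$ and end in $y$ and $z$, then~\eqref{eq:2opt} implies $\dfc(y,q,z)\le4\eta$. Thus a tiny cluster can be left twice only in almost opposite directions, and the same holds for entering it.

\begin{observation}\label{obs:pls}
For fixed $k$, the Euclidean TSP with the $k$-opt neighborhood is in PLS.
\end{observation}
\begin{proof}
A gain is a signed sum of at most $2k$ square roots of integers, so it is zero or moderate. Hence improving moves can be recognized in polynomial time. They remain improving when the lengths are rounded to polynomially many bits, which gives an integer objective.
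\end{proof}

\section{Switch networks are PLS-hard}\label{sec:net}

\subsection{Switch networks}

Let $\lambda>0$ be a small absolute constant, to be fixed in Lemma~\ref{lem:order}. A network consists of wires and switches.

A \emph{wire} is a sequence of \emph{cells}. Each cell has a back and a front side and \emph{shows} a number on each of them. A \emph{simple} cell has one bit $\sigma$ and shows it on both sides. A \emph{compound} cell has a parameter $\mu\in(0,\lambda)$ and six bits $\sigma,t_1,\dots,t_5$. With $p=t_1$ and $q=t_5$, it shows the following numbers.
\[
\begin{array}{c|cc}
 &\text{back}&\text{front}\\\hline
\sigma=1&1+\lambda p&1+\mu q\\
\sigma=0&-\mu q&-\lambda p
\end{array}
\]

A \emph{switch} has a state $z\in\{0,*,1\}$ and four \emph{terminals} $A,B,C,D$. Each terminal is either unused or an end cell of a wire, and every end cell is a terminal. We write $a,b,c,d$ for the numbers that the terminals show to the switch, with $0$ for an unused terminal. The switches of type OR below have an additional bit $v$.

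The \emph{cost} of an assignment of all bits and states is the sum of
\begin{itemize}[nosep]
\item a \emph{bond} for any two consecutive cells, which depends on the numbers that they show to each other;
\item the term $\sum_{i=1}^4\omega_i[t_i\ne t_{i+1}]$ for each compound cell, with its own weights $\omega_i$;
\item a term $E_z(a,b,c,d,v)$ for each switch.
\end{itemize}
A \emph{move} flips one bit, or changes the state of one switch from $*$ to $0$ or $1$, or back. We minimize the cost.

\subsection{The construction}

We build a network from $f$. The number of cells on each wire may be any polynomially bounded number that is at least ten. It will be determined by the geometry.

\paragraph{Claims.}
There are two kinds of \emph{claims}, each with a \emph{condition} on $x\in\{0,1\}^n$. Let $j\in[m]$, $i\in[n]$, and $\beta\in\{0,1\}$.
\begin{itemize}
\item The \emph{keeper} $K_j$ has the condition $\bigvee_iK_{j,i}(x)$, where $K_{j,i}(x)=f_j(x[i\mapsto0])\wedge f_j(x[i\mapsto1])$.
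\item The \emph{mover} $M_{j,i,\beta}$ has the condition that $f(x[i\mapsto\beta])>f(x[i\mapsto1-\beta])$ and that these two numbers first differ in bit $j$.
\end{itemize}
Neither $K_{j,i}$ nor the condition of $M_{j,i,\beta}$ depends on $x_i$. Order the claims by increasing $j$, with $K_j$ before the movers of index $j$. The \emph{blockers} of a claim are all earlier movers. In addition, $K_j$ is a blocker of every $M_{j,i,\beta}$.

If $x$ is not a local optimum of $f$, let $M^*=M_{j^*,i^*,\beta^*}$ be the first mover $M_{j,i,\beta}$ whose condition holds and for which $x_i\ne\beta$. The claims \emph{wanted} at $x$ are $M^*$ and the keepers $K_j$ with $j<j^*$ and $f_j(x)=1$. For these keepers, $K_{j,i^*}(x)$ is true. If $x$ is a local optimum, no claim is wanted.

\paragraph{The support circuit.}
For every $K_{j,i}$ and every condition of a mover $M_{j,i,\beta}$, take a separate circuit of binary AND and OR gates whose inputs are literals of variables other than $x_i$. Join $K_{j,1},\dots,K_{j,n}$ by a tree of OR gates, and lead each condition to its claim. Insert SPLIT gates, which copy their input to at most two outputs, so that each literal, AND, and OR has at most one outgoing arc. Finally, subdivide every arc by a SPLIT with one output.

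Given $x$, we \emph{select} arcs, going backwards from the wanted claims. First select the arcs into these claims. If an output of an AND or a SPLIT is selected, select all its inputs. If the output of an OR is selected, select exactly one true input by a fixed rule, which in the tree of $K_j$ leads to $K_{j,i^*}$. Let $\tau_e(x)=[e\text{ is selected}]$. All selected arcs are true, and none of them starts at a literal of $x_{i^*}$.

Every gate and every claim becomes a switch. The two literals of $x_i$ together become one switch, the \emph{root} $i$.

\paragraph{The signal circuit.}
A second circuit, made of copy, negation, and conjunction gates, computes
\begin{itemize}[nosep]
\item for each claim, whether one of its blockers is in state $1$;
\item for each root $i$, the bit $\mathrm{push}_i$, which says whether some $M_{j,i,1}$ is in state $1$;
\item for each arc $e$, the bits $\tau_e(x)$ and $1-\tau_e(x)$, where $x$ is the vector of root states.
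\end{itemize}
This circuit, together with the claims and roots, is acyclic: the claims come first, in their order, then the roots, and then the bits $\tau_e$. Only copy gates have two outputs, and we subdivide every arc by two further copy gates. Each gate becomes a switch, called a \emph{signal gate}. Each arc becomes a \emph{signal wire} of simple cells, whose bonds are positive multiples of $[\sigma\ne\sigma']$.

\paragraph{Cables.}
Each arc $e$ of the support circuit becomes a \emph{cable}. It consists of a new switch, the \emph{feed}, an \emph{upper wire} from the feed to the source of $e$, and a \emph{lower wire} from the feed to the destination of $e$. In both wires, the back sides face the feed. All cells are compound, except possibly the one farthest from the feed. That cell is compound, and is called a \emph{driver}, if it is terminal $A$ of an AND, SPLIT, or OR. Otherwise it is simple.

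The bond between a cell with parameter $\mu$ and front value $y$ and the next cell, with back value $y'$, is
\begin{equation}\label{eq:bond}
J\,(1+\mu/2-y)\,y'.
\end{equation}
Each bond has its own weight $J$. For the simple cell of an upper wire we put $y'=1-\sigma$ in~\eqref{eq:bond}.

The \emph{elements} of a cable are its cells and its feed, listed from the source to the destination. A compound cell of the upper wire is \emph{on} if $\sigma=0$. Every other cell is on if $\sigma=1$, and the feed is on if $z=1$. Otherwise an element is \emph{off}. A cable is on (off) if all its elements are.

\paragraph{Switches.}
Table~\ref{tab:terminals} assigns the terminals, and Table~\ref{tab:costs} gives $E_0$ and $E_1$ for all types except OR. All weights are individual to the switch. If a signal wire starts at a terminal showing $y$, we also add $w'y$ to $E_0$ and $w'(1-y)$ to $E_1$.

\begin{table}[ht]
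\centering\small
\begin{tabular}{l|llll}
type&$A$&$B$&$C$&$D$\\\hline
signal gate&signal in&signal out&signal in or out&signal out\\
claim&cable in&signal out&``a blocker has state 1''&unused\\
root $i$&$\mathrm{push}_i$&cable out ($x_i$)&signal out&cable out ($\neg x_i$)\\
AND&cable in&cable out&cable in&unused\\
SPLIT&cable in&cable out&cable out&unused\\
OR&cable in&unused&cable out&cable in\\
feed of $e$&$\tau_e$&lower wire&upper wire&$1-\tau_e$
\end{tabular}
\caption{The terminals. Those that are not needed stay unused.}\label{tab:terminals}
\end{table}

\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
type&$E_0$&$E_1$\\\hline
signal gate&$0$&$w(\frac12-a)$, \ $w(a-\frac12)$, \ or \ $w(\frac32-a-c)$\\
claim&$0$&$J_A(1-a)+w(c-\frac12)$\\
root&$J_Bb$&$J_Dd+w(\frac12-a)$\\
AND&$J_Bb$&$J_A(1+\frac\mu2-a)+J_C(1-c)$\\
SPLIT&$J_Bb+J_Cc$&$J_A(1+\frac\mu2-a)$\\
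feed&$J_Bb+s_C(\frac12-d)c$&$J_Cc+s_B(\frac12-a)b+s_F(\frac12-a)$
\end{tabular}
\caption{The costs. The three signal gates are copy, negation, and conjunction, and $\mu$ is the parameter of the driver.}\label{tab:costs}
\end{table}

For these types, write $E_z=E_z^b+E_z^d+E_z^\circ$, where the first two summands collect the monomials containing $b$ and $d$, respectively. Put
\[
\Lambda=E_1^\circ-E_0^\circ,\qquad E_*=E_0^b+E_1^d+\tfrac12(E_0^\circ+E_1^\circ).
\]
Then
\begin{equation}\label{eq:steps}
E_*-E_0=\Lambda/2+(E_1^d-E_0^d),\qquad E_1-E_*=\Lambda/2-(E_0^b-E_1^b).
\end{equation}
For an OR, put $\Lambda=J_A(1+\mu/2-a)$ and
\begin{equation}\label{eq:or}
\begin{aligned}
E_0&=J_C\,c(1-d)-\nu v,\\
E_*&=\Lambda/2+\kappa\,d(1-v)+\kappa'(d-c)+\nu v,\\
E_1&=E_*+\Lambda/2+\kappa'(v-c).
\end{aligned}
\end{equation}
For every switch, the monomials containing $b$ agree in $E_0$ and $E_*$, and those containing $d$ agree in $E_*$ and $E_1$.

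\paragraph{Weights.}
List the parameters in the following order.
\begin{enumerate}[label=(W\arabic*)]
\item The weights $J$ in~\eqref{eq:bond} and $J_A,\dots,J_D$, in a topological order of the support circuit. Along a cable, they are listed from the source to the destination, so $J_C$ precedes $J_B$ at a feed. At a gate, the weights of the inputs precede those of the outputs.
\item The bond weights of the signal wires and the weights $w,w'$, in a topological order of the signal circuit, with $w$ before $w'$ at each switch.
\item For each cable, first $s_F,s_B,s_C$, and then $\omega_1,\dots,\omega_4,\mu$ for each compound cell, in order of distance from the feed. The $\mu$ of a driver is omitted here.
\item Finally $\kappa$, $\kappa'$, the parameters $\mu$ of the drivers, and $\nu$.
\end{enumerate}
Let $\Gamma=10^3/\lambda$. The weights in (W1) are $\Gamma^{-1},\Gamma^{-2},\dots$, and the last one is called $J_{\min}$. Every later parameter is $J_{\min}/\Gamma$ times its predecessor. All parameters are moderate. A move changes only a few terms, so in the comparisons below a term with an earlier parameter outweighs all terms with later ones. Here a product such as $J\mu$ counts as a term with the parameter~$\mu$.

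\paragraph{Directions.}
Every switch has two \emph{passages}, $AB$ and $CD$. The wires and passages form disjoint paths and cycles. We have not yet said whether a subdividing switch has its output at $B$ or at $C$. We use this freedom as follows.

\begin{lemma}\label{lem:orient}
The outputs can be chosen such that the wires and passages form no cycle, and the paths can be directed such that each switch has either the passages $A\to B$, $C\to D$ or the passages $B\to A$, $D\to C$.
\end{lemma}
\begin{proof}
Choose the first alternative at every switch that is neither subdividing nor a feed. The direction of an upper wire determines the alternative at its feed, and then the lower wire points the same way along the cable. At a subdividing switch, the direction of the input determines the alternative. An output at $B$ continues this direction, and an output at $C$ reverses it. So the subdividing SPLIT of each arc can produce the direction required at the destination. This fixes all feeds. On each signal arc, give the first subdividing gate its output at $C$, and use the second one to produce the required direction.

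The first subdividing gate has $B$ and $D$ unused. Hence every signal wire lies on a path that ends at an unused terminal. Every upper or lower wire continues through its feed into a signal wire. So there is no cycle.
\end{proof}

\subsection{Correctness}

The first lemma assumes nothing about the rest of the network. This will be important in Section~\ref{sec:final}.

\begin{lemma}\label{lem:exit}
Let a switch be in state $*$. If it is an OR, assume that flipping $v$ is not improving. Then the move to $0$ or the move to $1$ is improving.
\end{lemma}
\begin{proof}
First consider the types in Table~\ref{tab:costs}. We have $|\Lambda|\ge w/3$ for signal gates, claims, and roots, $|\Lambda|\ge J_A\mu/2$ for AND and SPLIT, and $|\Lambda|\ge s_F/3$ for feeds. The two brackets in~\eqref{eq:steps} are nonnegative, up to terms with later parameters. Thus $E_*>E_0$ if $\Lambda>0$, and $E_*>E_1$ if $\Lambda<0$.

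For an OR, the assumption gives $v=d$. Hence
\[
E_1-E_*=\Lambda/2+\kappa'(d-c),\qquad E_*-E_0=\Lambda/2+\kappa'(d-c)-J_C\,c(1-d)+2\nu d.
\]
If the driver is off, then $\Lambda\ge J_A$ and both differences are positive. Otherwise $|\Lambda|=J_A\mu/2$. Then both have the sign of $d-c$ if $c\ne d$, and the sign of $\Lambda$ if $c=d$. So $E_*$ lies strictly between $E_0$ and $E_1$.
\end{proof}

For the rest of this section, fix a local optimum of the network. By Lemma~\ref{lem:exit}, no switch is in state $*$. Let $x$ be the vector of root states. By~\eqref{eq:or}, an OR has $v=1$ in state $0$ and $v=d$ in state $1$.

By (W2), each cell of a signal wire is tied more strongly to its predecessor than to everything else. So every signal wire carries the state of its source. By~\eqref{eq:steps}, a signal gate is in state $1$ exactly if $\Lambda<0$. Thus the signal circuit is evaluated correctly.

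The source of a cable \emph{offers} it if $z=1$, and the destination \emph{holds} it if $z=1$. There are three exceptions:
\begin{itemize}[nosep]
\item a root offers the cable at $D$ if $z=0$;
\item an OR offers its output if $z=1$ or $d=1$;
\item an OR holds the cable at $D$ if $z=0$ and $c=1$.
\end{itemize}

\begin{lemma}\label{lem:sound}
The elements of a cable that are on form an initial segment. If this segment is nonempty, the cable is offered. If the cable is held, it is on. Consequently, a claim in state $1$ has a condition that is true at $x$.
\end{lemma}
\begin{proof}
Suppose an element is on, but the preceding element is off or, for the first element, the cable is not offered. This costs a weight $J$ from (W1). If the element is a cell, flipping its bit $\sigma$ saves at least $J$. If it is the feed, moving to $*$ saves at least $J/2$. In both cases, all new costs have later parameters, so the move is improving.

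Likewise, if a destination in state $1$ holds a cable whose last element is off, then moving to $*$ saves half of the corresponding weight $J_A$ or $J_C$ and is improving. The statement for the cable at terminal $D$ of an OR follows from the statement that its output is offered.

By induction from the roots, an arc whose cable has an element that is on is true at $x$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:cable}
A selected cable that is offered is on. An unselected cable that is not held is off. If the cable $e$ is on and has a driver, then the driver has $q=\tau_e(x)$.
\end{lemma}
\begin{proof}
Write $\tau=\tau_e(x)$. If a compound cell has $\sigma=1$, the bond~\eqref{eq:bond} to the next cell equals
\begin{equation}\label{eq:drive}
J\mu\,(\tfrac12-q)\,y'.
\end{equation}
The feed has a term of the same form for the first cell of the lower wire if it is on, with $\tau$ in place of $q$. It has such a term for the first cell of the upper wire if it is off, with $1-\tau$ in place of $q$. Call the respective wire \emph{fed}.

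Consider the maximal run of compound cells with $\sigma=1$ at the start of the fed wire. Each of them has $y'=1+\lambda p$, so by~\eqref{eq:drive} and (W3) its bit $p$ equals the preceding $q$. The weights $\omega_1,\dots,\omega_4$ then force $t_1=\dots=t_5$. Hence all cells of the run have $q=\tau$ in a lower wire and $q=1-\tau$ in an upper wire. This proves the last assertion. It also shows that, for each cell of the run and for the cell after it, the term~\eqref{eq:drive} favors being on if $\tau=1$ and being off if $\tau=0$.

Suppose that $\tau=1$ and that the cable is offered but not on. Consider its first element that is off. Alternatively, suppose that $\tau=0$ and that the cable is neither held nor off, and consider its last element that is on. We show that changing this element is improving.

If it is the feed, then both adjacent cells have $\sigma=0$ by Lemma~\ref{lem:sound}. So the term $s_F(\frac12-\tau)$ decides the signs in~\eqref{eq:steps}, and the move to $*$ is improving.

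Otherwise, by Lemma~\ref{lem:sound}, it is a cell of the fed wire, and all cells between it and the feed belong to the run. Flipping its bit $\sigma$ therefore gains in~\eqref{eq:drive}. If the cell has a successor in its wire, that successor has $y'=0$ or $y'=-\mu'$ for a later parameter $\mu'$. If the cell is the end of its wire, the cost of the switch there increases at most by terms with $\kappa$ and $\kappa'$, because the cable is offered in the first case and not held in the second. So the flip is improving.
\end{proof}

\begin{lemma}\label{lem:target}
Every selected cable is on. If all claims that are not wanted are in state $0$, then every unselected cable is off.
\end{lemma}
\begin{proof}
If the cable $e$ at terminal $A$ of an AND, SPLIT, or OR is on, then Lemma~\ref{lem:cable} gives
\begin{equation}\label{eq:driver}
J_A(1+\mu/2-a)=J_A\mu\,(\tfrac12-\tau_e(x)).
\end{equation}

For the first statement, we show by induction from the roots that selected cables are offered, and apply Lemma~\ref{lem:cable}. A root offers its true literal. Consider an AND or SPLIT with a selected output. Its inputs are selected and hence on, so $\Lambda<0$ by~\eqref{eq:driver}, and it is in state $1$ by~\eqref{eq:steps}. Now suppose an OR does not offer its selected output. Then $z=c=d=0$, so the selected input is the one at $A$. Thus $E_*-E_0=\Lambda/2+2\nu<0$, a contradiction.

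For the second statement, we show by induction from the claims that unselected cables are not held. For cables into claims, this is the assumption. Suppose an AND or SPLIT in state $1$ has an unselected input. Then all its cables are unselected, its outputs are off, and its inputs are on. By~\eqref{eq:driver}, $E_1-E_*=\Lambda/2>0$, a contradiction.

It remains to consider an OR. By induction, $c=1$ only if its output is selected. Suppose it holds an unselected cable at $A$, so that $z=1$ and $\Lambda>0$. If $c=1$, then the cable at $D$ is selected and $d=1$. Hence $c\le d=v$ and $E_1>E_*$. Suppose finally that it holds an unselected cable at $D$. Then $z=0$ and $c=d=v=1$, and the cable at $A$ is selected. Hence $E_*-E_0=\Lambda/2+2\nu<0$. Both cases contradict local optimality.
\end{proof}

\begin{theorem}\label{thm:net}
In every local optimum of the network, the root states form a local optimum of~$f$.
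\end{theorem}
\begin{proof}
Suppose $x$ is not a local optimum, and let $M^*$ be as above. By~\eqref{eq:steps} and Lemma~\ref{lem:sound}, a claim is in state $1$ if and only if its cable is on and all its blockers are in state $0$. We show by induction along the order of the claims that exactly the wanted claims are in state $1$.

Consider a keeper $K_j$ before $M^*$. If it is wanted, its cable is on and its blockers are in state $0$. Otherwise $f_j(x)=0$, which also covers $j=j^*$, and so its condition is false.

Consider a mover $M_{j,i,\beta}$ before $M^*$ whose condition is true. By the choice of $M^*$, we have $x_i=\beta$. Hence $f_j(x)=1$ and $j<j^*$, and its blocker $K_j$ is in state $1$.

The cable of $M^*$ is on and its blockers are in state $0$, so $M^*$ is in state $1$. It blocks all later claims. This completes the induction.

By Lemma~\ref{lem:target}, the cables at root $i^*$ are off, so this root has $b=d=0$. As $M^*$ is the only mover in state $1$, we have $\mathrm{push}_{i^*}=\beta^*\ne x_{i^*}$. By~\eqref{eq:steps}, moving this root to $*$ is improving, a contradiction.
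\end{proof}

\section{All 2-optimal tours follow a skeleton}\label{sec:skel}

We now construct a set of \emph{sites} in $\mathbb R^3$, the \emph{skeleton}. It depends only on how the wires connect the switches. Later each site is replaced by at most ten points very close to it.

Fix a line, the \emph{axis}. A \emph{page} is a half-plane bounded by the axis. A point is described by its position along the axis, its distance $r$ from the axis, called its \emph{radius}, and the angle of its page.

\subsection{The construction}

\paragraph{Segments and junctions.}
For a number $M$ determined below, put a \emph{spine site} on the axis at each of the positions $1,3,\dots,2M-1$. Between two consecutive spine sites lies a \emph{junction}. We call these two sites $L$ and $R$, in an order specified below. The junction has a \emph{center} $V$ midway between them and two \emph{feet} $F$ and $G$ near $V$. The foot $F$ belongs to $L$, and $G$ belongs to $R$. There is one more foot at each of the positions $0$ and $2M$. So every spine site has two feet. These three sites form a \emph{segment}, which we direct by increasing position.

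\paragraph{Links.}
Join the directed paths of Lemma~\ref{lem:orient} into one directed cycle by adding \emph{idle wires} between unused terminals. These wires have no cells. Give every switch a block of two consecutive segments. Give every wire, idle or not, two blocks of one segment each, its \emph{relays}. Arrange the blocks along the axis, with a switch first and last. Put one \emph{spare} segment between consecutive blocks and at both ends. This determines $M$.

The junction within the block of a switch represents that switch, with
\begin{equation}\label{eq:roles}
(A,B,C,D)=\begin{cases}(F,L,R,G)&\text{for a feed,}\\(R,G,F,L)&\text{for all other switches.}\end{cases}
\end{equation}
By Lemma~\ref{lem:orient}, we can choose the order of $L$ and $R$ such that both passages are directed like their segments. All other junctions are \emph{corners}. At a corner, $R$ is the site of the spare segment.

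A \emph{link} joins the last foot of one segment to the first foot of another. Replace each wire by three links that lead through its two relays. In one idle wire, replace the middle link by links that lead through all spare segments in order of decreasing position. The segments and links now form one directed cycle, and no link has both feet at the same junction.

\paragraph{Pages.}
Let $N\ge200M$ be a polynomially bounded integer that exceeds a sufficiently large absolute constant. Asymptotic notation in this section refers to $N\to\infty$. Put
\[
\rho=10^{-4},\qquad\gamma=N^{-5},\qquad\delta=N^{-20}.
\]
Every link gets its own page, which contains its two feet. The pages are spanned by rational unit vectors, any two angles differ by at least $1/N$, and each angle is within $0.1$ of a \emph{nominal} angle in $\{0,\pi/2,\pi,3\pi/2\}$.

The two links at a switch get exactly opposite pages with nominal angles $0$ and $\pi$. This is possible because no link has feet at two switch junctions. The other links between non-spare segments get nominal angle $0$. At each corner, at most one link has been treated so far. Every link meets at most two others at junctions, so we can choose the remaining nominal angles greedily such that they differ at every junction.

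\paragraph{Feet.}
We give the feet of a junction by their offset from $V$ towards $R$ and their radius. At a corner, $F=(\gamma,\rho)$ and $G=(3\gamma,\rho)$. At a switch, $G=(\gamma,\rho)$ and $F=(0,\rho')$, where $\rho'=\rho+O(\gamma)$ solves
\begin{equation}\label{eq:tie}
|VF|-|RF|=|VG|-|RG|.
\end{equation}
The feet at positions $0$ and $2M$ have radius $\rho$.

\paragraph{Shape of a link.}
Let the feet of a link have positions $x_1<x_2$. Within its page, the link is the convex polygonal path from the first foot through the points with position and radius
\[
(x_1-N,\,N^5),\qquad\Bigl(\tfrac{x_1+x_2}2,\ N^5+N+\tfrac{x_2-x_1}2\Bigr),\qquad(x_2+N,\,N^5)
\]
to the second foot. The middle point is the \emph{apex}, and the angle there is a right angle. The apex divides the link into two \emph{sides}. Each side consists of a \emph{roof}, followed by an almost radial \emph{leg}.

Divide each of the four straight pieces into equal steps of length $\delta+O(\delta^2)$, and make all division points sites. We are free to add one step on a leg, which we use later to adjust a parity. Finally, move the link sites other than the feet by at most $\delta^3$ within their pages, so that every link becomes strictly convex and no moved site is collinear with two other sites. To do so, first bend the pieces slightly. Then choose the sites one at a time from a much finer rational grid, avoiding polynomially many lines. A \emph{link edge} joins consecutive sites of a link.

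There are polynomially many sites, and their coordinates are algebraic of bounded degree and polynomial bit length. Hence every nonzero signed sum of at most four distances between sites is moderate. Let $g_0$ be a moderate positive lower bound on their absolute values. A \emph{blow-up} replaces each site by a nonempty set of points within distance $g_0/100$ of it. A 2-opt move is improving in a blow-up whenever its gain, computed with the sites in place of the points, is positive.

\subsection{Tour characterization}

For a site $q$ on a side, let $q^-$ be the next site towards the foot. Sites in this direction are \emph{below} $q$. A site $y$ is \emph{remote} from $q$ if $|qy|\ge N^{-3}$ and the angle between $y-q$ and each edge of the side below $q$, directed towards the foot, has cosine at least $N^{-5}$. If $q$ is a foot, we use the direction of its leg. A site is \emph{outside} if it does not belong to the link under consideration.

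\begin{lemma}\label{lem:remote}
Let $q$ be a site of a side.
\begin{enumerate}[label=(\alph*),nosep]
\item If $q$ is on the leg, then every site $y$ that is not on this side and has $r(y)\le r(q)+O(\gamma)$ is remote.
\item If $r(q)\ge N^5-10N$, then every outside site $y$ is remote. Moreover, $y-q$ has a component $\Omega(N^3)$ towards the axis and a component $O(N)$ along it.
\item If $q$ is on the roof, then every site of the other side with radius less than $N^5-10N$ is remote.
\end{enumerate}
\end{lemma}
\begin{proof}
All positions differ by $O(N)$. For an outside site $y$, the component of $y-q$ towards the axis is at least $r(q)-r(y)\cos(1/N)$. In (a) and (b) this is $\Omega(r(q)N^{-2})$, while $|qy|=O(r(q)+N)$. A leg deviates from the radial direction by an angle $\Theta(N^{-4})$, and a roof by $\pi/4$. So the component along the axis contributes $O(N^{-3})$ to the inner product for a leg and $O(N)$ for a roof. This is negligible in the respective cases, and the cosine is $\Omega(N^{-3})$.

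For a site of the other side in (a), the positions differ by at least $1$, and the leg leans towards that side. Since $\gamma=o(N^{-4})$, the cosine is $\Omega(N^{-4})$. In (c), the radii differ by more than $9N$ and the positions by at most $3N$.
\end{proof}

\begin{lemma}\label{lem:advance}
Let $q$ be a site of a side, other than its foot. Let each of $y$ and $z$ be below $q^-$ on this side or remote from $q$. Then $|qz|+|q^-y|>|qq^-|+|yz|$.
\end{lemma}
\begin{proof}
The edges of a side have directions within an angle $\pi/4+o(1)$ of each other.

First let $y$ be the site after $q^-$. Then $|q^-y|-|qq^-|=O(\delta^2)$, whereas $|qz|-|yz|=\Omega(\delta N^{-5})$.

Otherwise $|q^-y|\ge1.8\delta$. Write the difference of the two sides of the inequality as
\[
\bigl(|qz|-|q^-z|-|qq^-|\bigr)+\dfc(y,q^-,z).
\]
The bracket is at least $-0.3\delta$ if $z$ is on the side, and at least $-1.01\delta$ if $z$ is remote. If both $y$ and $z$ are remote, then~\eqref{eq:defect} gives a defect $\Omega(N^{-13})$, which suffices. Otherwise the angle at $q^-$ is at most $\pi/2$, so the defect is at least
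\[
|q^-y|+|q^-z|-\sqrt{|q^-y|^2+|q^-z|^2}.
\]
This exceeds $0.7\delta$ if $z$ is on the side, and $1.7\delta$ if $z$ is remote.
\end{proof}

\begin{lemma}\label{lem:links}
A 2-optimal tour of a blow-up visits the points of each link site consecutively and contains all link edges.
\end{lemma}
\begin{proof}
No link site lies on the line segment between two other sites. For the feet this follows from Lemma~\ref{lem:remote}(a) and the perturbation, and for the other link sites from the perturbation alone. All defects at a link site are therefore positive, so the tour leaves it only once.

Call a site $q$ of a side \emph{bad} if the edge $qq^-$ is missing. Suppose there is a bad site, and let $p$ be one of maximum radius. Every link site of larger radius that is not a foot has both its link edges. Hence all ends of non-link edges of the tour have radius at most $r(p)+O(\gamma)$. Direct the tour such that it leaves $p$ by a non-link edge $p\to z$, and let $p^-\to y$ be the edge leaving $p^-$. By~\eqref{eq:2opt}, Lemma~\ref{lem:advance} cannot apply to $p,y,z$.

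By Lemma~\ref{lem:remote}(a), it follows that $p$ is on a roof. By parts (b) and (c), it follows further that the other side of the link has a bad site of radius at least $N^5-10N$. Let $p'$ be its highest bad site. The tour contains a path
\[
z'\to p'\to\dots\to p\to z
\]
whose inner edges are the link edges over the apex. Possibly $p=p'$ is the apex. Since the tour has no subtour, $z\ne p'$ and $z'\ne p$. Let $y'\to p'^-$ be the edge entering $p'^-$. Let $S$ consist of $p$ and the sites below it on its side, and define $S'$ likewise for $p'$. Each of $y,z,y',z'$ is in $S\cup S'$ or outside.

As the link is strictly convex, two tour edges whose ends alternate along it would cross, which is impossible. If $p\ne p'$, this excludes that both $z\in S'$ and $z'\in S$. If $p=p'$, we avoid this case by reversing the tour. Two cases remain.

\emph{Case 1: $z\notin S'$.} Since Lemma~\ref{lem:advance} does not apply, $y\in S'$. If $z\in S$, then $pz$ and $p^-y$ cross. So $z$ is outside. We have $r(y)\le r(p)$, so by Lemma~\ref{lem:remote}(b) the angle between $y-p$ and $z-p$ is at most $\pi/2+o(1)$. Consider the gain $|pz|+|p^-y|-|pp^-|-|yz|$. If $|py|>10\delta$, it is at least $\dfc(y,p,z)-2|pp^-|>0$ by~\eqref{eq:defect}. Otherwise $|yz|\le|pz|+o(\delta)$, and $|p^-y|\ge1.4\delta$ because of the right angle at the apex. The gain is positive again.

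\emph{Case 2: $z\in S'$ and $z'\notin S$.} If $y'\notin S$, then Lemma~\ref{lem:advance} applies to $p',y',z'$ and contradicts~\eqref{eq:2opt} for the reversed tour. If $y'\in S\setminus\{p\}$, then $z\ne p'^-$, and $pz$ and $y'p'^-$ cross. So $y'=p$, which means that $z=p'^-$. In particular, $p'$ is not the apex. If $z'\in S'$, then $pp'^-$ and $z'p'$ cross. So $z'$ is outside, and Lemma~\ref{lem:remote}(b) gives
\[
|z'p|-|z'p'|\le r(p)-r(p')+o(|pp'|).
\]
The move that removes $z'\to p'$ and $p\to p'^-$ therefore has gain at least
\[
|pp'^-|-|p'p'^-|-\bigl(r(p)-r(p')\bigr)-o(|pp'|).
\]
Suppose $p'^-$ is on the roof, and let $t$ be the distance of $p'$ from the apex. Then $|pp'^-|-|p'p'^-|\ge t-o(t)$, $r(p)-r(p')\le0.71t$, and $|pp'|\le2t$. So the gain is positive. Otherwise $p'$ is on the leg. Then the positions of $p$ and $p'$ differ by $\Omega(N)$ and their radii by $O(N)$, so the gain is $\Omega(N)$.

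Both cases contradict 2-optimality.
\end{proof}

For two of the sites $L,R,F,G$ of a junction, say $X$ and $Y$, the junction is in \emph{state} $XY$ if the tour contains the path $X,V,Y$ and an edge between the other two sites.

\begin{lemma}\label{lem:spine}
A 2-optimal tour of a blow-up visits the points of each site consecutively, and each junction is in one of its six states.
\end{lemma}
\begin{proof}
Consider the tour edges between different sites that are not link edges. By Lemma~\ref{lem:links}, they join feet and sites on the axis. Each foot meets one of them, and each site on the axis meets a positive even number of them.

For $0\le j<2M$, consider the slab of positions in $[j+\frac14,j+\frac34]$. An odd number of feet precede it, so an odd number of these edges cross it. Two edges crossing it in the same direction would give a move of gain at least $1-10\rho$. So exactly one edge crosses each slab.

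Consequently, a spine site meets exactly two such edges, one to each side, and no such edge passes over it. Thus each of $L,R,F,G$ has exactly one edge to another site among $L,R,F,G,V$. If $V$ were visited twice, it would lie between its two predecessors and also between its two successors. But $G$ is not opposite to any of $L,R,F$ as seen from~$V$.
\end{proof}

We call the states $LF$ and $RG$ \emph{straight}, $LG$ and $RF$ \emph{twisted}, and $LR$ and $FG$ \emph{skipping}. These three classes correspond to the three pairings of $L,R,F,G$. Two states of different classes differ by an exchange of two edges. Let $\ell(XY)$ be the total length of the three edges of state $XY$, measured between sites.

\begin{lemma}\label{lem:lengths}
The skipping states are longer than the other four. Moreover,
\begin{align*}
\ell(LF)=\ell(LG)=\ell(RG)&<\ell(RF)&&\text{at a switch,}\\
\ell(LF)<\ell(LG)<\ell(RG)&<\ell(RF)&&\text{at a corner.}
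\end{align*}
\end{lemma}
\begin{proof}
The four non-skipping states have length $\ell_0+O(\gamma)$, where $\ell_0=1+\rho+\sqrt{1+\rho^2}$. The pages of $F$ and $G$ form an angle of at least $\pi/2-0.2$, so the skipping states have length at least $2+1.2\rho$.

At a switch, the first equality is~\eqref{eq:tie}, the second follows from $|LF|=|RF|$, and $\ell(RF)-\ell(LF)=|LG|-|RG|>0$. At a corner, the four lengths are $\ell_0+j\gamma/\sqrt{1+\rho^2}+O(\gamma^2)$ for $j=-3,-1,1,3$.
\end{proof}

Deleting the center and the three edges of a junction from a tour leaves two paths. They pair up $L,R,F,G$, and we call this the \emph{outer pairing}. A state completes the two paths to a tour if and only if its pairing differs from the outer one.

\begin{lemma}\label{lem:untwist}
Consider a tour as in Lemmas~\ref{lem:links} and~\ref{lem:spine} without skipping junctions. If all junctions are straight, then twisting any one of them yields a tour. Otherwise there is a twisted junction such that making it straight yields a tour.
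\end{lemma}
\begin{proof}
If all junctions are straight, the tour traverses all segments in the same direction. At each junction, it then enters through both $L$ and $G$ or leaves through both. The outer pairing always pairs an entering with a leaving end, so it is not the twisted pairing.

For the second statement, suppose that the outer pairing is straight at every twisted junction. Direct the tour. At every junction, the straight pairing then pairs entering with leaving ends. So the directions that the tour gives to the links and spine sites are also a consistent direction of the tour in which all junctions are straight. By the first paragraph, $L$ and $G$ are both entering or both leaving at every junction. But a twisted junction joins them, a contradiction.
\end{proof}

\section{Euclidean TSP with the 2-opt neighborhood is PLS-complete}\label{sec:final}

We now choose a blow-up in which the tour length reproduces the cost of the network.

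\subsection{The construction}

The \emph{intended} state of a corner is $LF$. The intended states of a switch are its three shortest ones. By~\eqref{eq:roles}, they have the following edges, and we name them as in Section~\ref{sec:net}:
\begin{equation}\label{eq:states}
0\colon\ AV,\ VB,\ CD;\qquad *\colon\ BV,\ VD,\ AC;\qquad 1\colon\ CV,\ VD,\ AB.
\end{equation}
When the corners are in their intended state, each wire is a path of sites between two terminals. If the wire is not idle, we put one cell on each of these sites. This fixes the lengths of the wires, and hence the weights. The center of an OR carries the bit $v$, and we treat it as a simple cell. Every other site becomes a single point. By~\eqref{eq:roles}, \emph{every compound terminal is a spine site}.

\paragraph{Contexts and planes.}
The \emph{contexts} of a cell are the unit vectors from its site to the sites adjacent to it in some intended state. By~\eqref{eq:states}, the terminals $A,C$ and the center of an OR have four contexts, and the terminals $B,D$ have three. All other cells have two.

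The contexts of a cell are distinct and lie in a plane through the axis. For the terminals and the center of a switch, this is the plane of its two opposite pages. For a link site it is the plane of its page, and for the center of a corner it is the plane of the page of $F$. For the spine site of a relay we take the plane of angle $0$. All these pages have nominal angle $0$ or $\pi$. So we can choose unit normals $\bn$ of the planes whose pairwise inner products exceed $0.9$.

\paragraph{Sizes.}
Along each wire, the cells are alternately \emph{large} and \emph{small}. The terminals $B,D$ of a feed and $D$ of an OR are large. All other terminals, and the centers of the ORs, are small. We arrange the required parity by the optional extra step on a leg.

Let $\eps>0$ be a parameter. Each cell $S$ has a signed \emph{size} $H_S$, which is $h_S\eps^2$ if $S$ is large and $h_S\eps^3$ if $S$ is small. The numbers $h_S$ will be moderate and independent of $\eps$. From now on, $O(\cdot)$ refers to $\eps\to0$ and hides factors $2^{\mathrm{poly}}$ that do not depend on $\eps$.

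\paragraph{Points.}
A simple cell consists of the two points $S\pm H_S\bn$. Its bit is $1$ if $S-H_S\bn$ is on its back side. For the center of an OR, the back side is the one joined to $B$ or $C$.

For a compound cell, choose a unit vector $\be$ in its plane such that all contexts $\bu$ satisfy
\begin{equation}\label{eq:admissible}
|\bu\cdot\bn|\le10^{-3},\qquad-0.8\le\bu\cdot\be\le10^{-3}.
\end{equation}
At a spine site, take $\be$ perpendicular to the axis. Then~\eqref{eq:admissible} holds for the neighbors in all states of the adjacent junctions, intended or not. Every other compound cell has two contexts, which form an angle of at least $\pi/2-0.01$. There we take $\be$ opposite to their bisector.

Let $\bt=\bn\times\be$ and $\zeta=10^{-2}$, and write $(\alpha_1,\alpha_2,\alpha_3)$ for $S+\alpha_1|H_S|\be+\alpha_2H_S\bn+\alpha_3|H_S|\bt$. The cell consists of five pairs of points:
\begin{align*}
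P_p&=(0,\,-1-2\lambda p,\,0)\quad(p=0,1),&X_\pm&=(\zeta,\,-1-\lambda,\,0)\pm\mathbf m,\\
Q_q&=(0,\,1+2\mu q,\,0)\quad(q=0,1),&Z_\pm&=(\zeta,\,1+\mu,\,0)\pm\mathbf m',\\
Y_\pm&=(2\zeta,\,0,\,\pm\lambda).
\end{align*}
The vectors $\mathbf m,\mathbf m'=O(\eps^5)$ are chosen below.

A path through the cell is \emph{regular} if it visits the pairs consecutively in the order $P,X,Y,Z,Q$ or in the reverse order. We put $\sigma=1$ if the pair $P$ is on the back side. The bits $t_1,\dots,t_5$ record the order within the five pairs, read from $P$ to $Q$, in such a way that the path has the ends $P_p$ and $Q_q$.

The \emph{outer points} of a cell are its two points if it is simple, and $P_0,P_1,Q_0,Q_1$ if it is compound. An outer point has the form $S+h\bn$, and we call $h$ its \emph{height}. The number shown by the cell is $\frac12(1-h/H_S)$ on its back side and $\frac12(1+h/H_S)$ on its front side, where $h$ is the height of the end of the path on that side. This agrees with Section~\ref{sec:net}.

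Thus every assignment of the network corresponds to a set of edges. Flipping a bit reverses a cell or a pair, which is a 2-opt move. A move of a switch exchanges two edges in~\eqref{eq:states} and keeps all bits.

\subsection{Lengths of the tours}

We allow the following \emph{adjustments}.
\begin{itemize}[nosep]
\item A large cell may be \emph{lifted}, that is, translated by $g\bn$ with $g=O(\eps^2)$.
\item An outer point of $S$ may be moved by a vector $\xi=O(\eps^2|H_S|)$ parallel to the plane of $S$.
\item The pairs $X$ and $Z$ may be moved by $O(\eps^2|H_S|)$ along $\bn$.
\item The center of a switch may be moved by $O(\eps^4)$ within the plane of the switch.
\end{itemize}

\begin{lemma}\label{lem:realize}
The sizes, the vectors $\mathbf m,\mathbf m'$, and the adjustments can be chosen such that the edge set of every assignment has length
\[
\ell^*+\eps^5\cdot\mathrm{cost}+O(\eps^6),
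\]
where $\ell^*$ does not depend on the assignment. The points can be computed to polynomially many bits in polynomial time.
\end{lemma}
\begin{proof}
Consider an edge between sites $S$ and $S'$ with direction $\bu$. Let its ends have the heights $h,h'$, lifts $g,g'$, and displacements $\xi,\xi'$, where a single point has height and lift $0$. The normals are perpendicular to $\bu$, so the edge has length
\begin{equation}\label{eq:expand}
|SS'|+\frac{(g+h)^2+(g'+h')^2-2(g+h)(g'+h')\,\bn\cdot\bn'}{2|SS'|}-(\xi-\xi')\cdot\bu+O(\eps^6).
\end{equation}

Shown numbers are affine functions of heights. So $\eps^5$ times a bond or a switch cost is a sum of products $hh'$, linear terms, and a constant. We can distribute these products and linear terms over the corresponding edges. Indeed, by~\eqref{eq:states}, the terminals $A$ and $C$ have a different edge in each state. The edge at $B$ is the same in states $0$ and $*$, and so are the monomials containing $b$. The same holds for $D$ in states $*$ and $1$. For an OR, arbitrary coefficients of $v$ in the three states can be distributed over $AV$, $VD$, and $CV$. We now match the terms in five steps.

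\emph{Step 1: products.} No two large cells are adjacent, and $hh'=O(\eps^6)$ for two small cells. The edges between a large and a small cell are the edges within wires, $AB$ and $CD$ at a feed, and $CD$ and $VD$ at an OR. These are exactly the edges for which the cost has a product term. Each such term prescribes a moderate value of $h_Sh_{S'}$.

These edges form a forest. Indeed, a component is a path, or a path with the center of one OR attached. The path consists of at most a signal wire, a lower wire, an upper wire, and another signal wire, since no such edge continues a signal wire at its source. So we can choose the $h_S$ successively, and they are moderate.

\emph{Step 2: squares.} The term $h^2$ is $O(\eps^6)$ for a small cell and constant for a simple cell. A large compound cell has at most three contexts. Three distinct unit vectors in a plane are affinely independent. Hence \emph{every function on at most three contexts has the form $\xi\cdot\bu+\mathrm{const}$}. The value of $h^2$ is the same at $P_0$ and $Q_0$. By moving $P_1$ and $Q_1$, we therefore make their excess in~\eqref{eq:expand} independent of the context. What remains is an affine function of $p$ and~$q$.

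\emph{Step 3: linear terms.} For a cell and a context $\bu$, let $\psi(\bu)=O(\eps^2)$ be the actual coefficient of $h$ on that edge minus the required one. Moving each outer point by a further $h\theta$, for a vector $\theta$ in the plane, subtracts $\theta\cdot\bu$ from $\psi(\bu)$. For a cell with at most three contexts, this can make $\psi$ constant.

A cell with four contexts is small, and in one context its neighbor is large. This neighbor is $D$ for the center of an OR, and the next cell of the wire for a terminal $A$ or $C$. Lifting it changes the function $\psi$ of our cell in this context only, by any desired amount $O(\eps^2)$. So we can make $\psi$ affine in $\bu$. We first choose the lifts for the centers, which also affects the terminals $C$ of the ORs. Then we choose the lifts for the terminals $A$ and $C$, which affects no other cell with four contexts. Finally, we choose $\theta$ for every cell such that $\psi$ becomes constant.

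The remaining error of a cell is $\psi$ times the sum of the heights of its two ends. This is $0$ for a simple cell and an affine function of $p$ and $q$ for a compound cell.

\emph{Step 4: inner edges.} Without adjustments and with $\mathbf m=\mathbf m'=0$, all regular paths through a compound cell have the same length, by symmetry. Up to $O(\eps^6)$, the displacements of the outer points add another affine function of $p$ and $q$. Moving $X$ along $\bn$ changes $|P_0X|-|P_1X|$ at a moderate rate, and the same holds for $Z$ and $Q_0,Q_1$. We use this to cancel all the affine functions of $p$ and $q$ collected so far.

Let $\bu_P$ and $\bu_Y$ be the unit vectors from the midpoint of $X$ to its two neighbors on the path. Up to $O(\eps^6)$, the vector $\mathbf m$ contributes $\pm\mathbf m\cdot(\bu_P-\bu_Y)$, with the sign given by $t_2$. Flipping $t_1$ changes $\bu_P$ by a nonzero multiple of $\bn$. Flipping $t_3$ changes $\bu_Y$ by a nonzero multiple of $\bt$. The average of $\bu_P-\bu_Y$ has a nonzero component along $\be$. These three vectors are linearly independent. So we can choose $\mathbf m$ such that its contribution is $\eps^5(\omega_1[t_1\ne t_2]+\omega_2[t_2\ne t_3])$ plus a constant. In the same way, $\mathbf m'$ produces the terms with $\omega_3$ and $\omega_4$.

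\emph{Step 5: constants.} By Lemma~\ref{lem:lengths}, what remains at a switch is a number $O(\eps^4)$ for each of its three states. As functions of $V$, the differences $\ell(LF)-\ell(LG)$ and $\ell(RG)-\ell(LG)$ have gradients of length about $2$. The first is almost radial, and the second is parallel to the axis. So moving $V$ by $O(\eps^4)$ makes the three numbers equal. By~\eqref{eq:expand}, this changes all other terms by $O(\eps^6)$.

Apart from the products in Step~1, we have solved only linear systems of bounded size with moderate determinants. This gives the bound on the running time.
\end{proof}

\subsection{Correctness}

Choose $\eps=2^{-\mathrm{poly}}$ so small that the points form a blow-up and that all errors $O(\eps^6)$ are negligible compared to $\eps^5$ times the smallest positive gain in the network. We also require that the adjustments other than translations of a cell are negligible compared to $\lambda|H_S|$. Round the coordinates to precision $\eps^7$, keeping the points distinct, and scale them to integers. This is our TSP instance. We continue to use the unscaled coordinates.

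\begin{lemma}\label{lem:order}
For a sufficiently small absolute constant $\lambda$, the following holds. If the directions from a compound cell to its two neighbors in a 2-optimal tour satisfy~\eqref{eq:admissible}, then the path through the cell is regular.
\end{lemma}
\begin{proof}
Measure lengths in units of $|H_S|$. By Lemma~\ref{lem:spine}, exactly one edge enters the cell and exactly one leaves it. Up to $O(\lambda)$, the five pairs lie at the points
\[
(0,-1),\quad(\zeta,-1),\quad(2\zeta,0),\quad(\zeta,1),\quad(0,1)
\]
of the plane spanned by $\be$ and $\bn$. These are in strictly convex position. By~\eqref{eq:admissible}, the direction of the leaving edge is bounded away from all lines through two of them. So two edges leaving one pair would have a defect of at least an absolute constant. For small $\lambda$, each pair is therefore visited consecutively.

Two edges leaving the group $P\cup X$ would have length almost $1$ or more, and would form an angle of at most $\pi/2+0.03$. By~\eqref{eq:defect}, their defect would exceed $0.4$, whereas the group has diameter about $\zeta$. So this group is visited consecutively, and so is $Z\cup Q$.

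Suppose $Y$ comes first. Remove the entering edge and the edge between the two groups. The corresponding 2-opt move changes the length of the entering edge by at most $0.03$, and it replaces an edge of length about $2$ by one of length about $1$. So it is improving. By symmetry, $Y$ does not come last either.

Finally, suppose the path starts with $X,P,Y$. Reversing $X,P$ has gain at least
\[
\sqrt{1+4\zeta^2}-\sqrt{1+\zeta^2}-10^{-3}\zeta-O(\lambda)>0.
\]
The same argument applies to $Z,Q$ and to the other end of the path.
\end{proof}

We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership in PLS is Observation~\ref{obs:pls}. The instance is constructed from $f$ in polynomial time. Let $T$ be a 2-optimal tour. By Lemmas~\ref{lem:links} and~\ref{lem:spine}, it contains all link edges, visits each site once, and puts each junction into one of six states.

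No junction is skipping. Otherwise at least one of the states $LF$ and $LG$ would differ from the outer pairing. Changing to that state would be a 2-opt move, and it would be improving by Lemma~\ref{lem:lengths}.

No junction is twisted. Otherwise Lemma~\ref{lem:untwist} gives a twisted junction for which both changes to a straight state are 2-opt moves. If it is a corner or is in state $RF$, the change to $LF$ is improving by Lemma~\ref{lem:lengths}. So it is a switch in state $*$. Its compound terminals are spine sites, so their paths are regular by Lemma~\ref{lem:order}, whatever the states of the other junctions are. Hence $a,b,c,d$ are defined. A move of this switch or of its bit $v$ changes only the three edges in~\eqref{eq:states}. By Lemma~\ref{lem:realize}, its gain is therefore $\eps^5$ times the gain in $E_z$, up to $O(\eps^6)$. By Lemma~\ref{lem:exit}, one of these moves is improving, a contradiction.

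So all junctions are straight, and by Lemma~\ref{lem:untwist} every change to a twisted state is a 2-opt move. By Lemma~\ref{lem:lengths}, no corner is in state $RG$. Thus all junctions are in intended states, and all compound cells are traversed regularly by Lemma~\ref{lem:order}. This means that $T$ is the edge set of an assignment in which no switch is in state $*$.

Every move of the network from this assignment is a 2-opt move of $T$. By Lemma~\ref{lem:realize}, the assignment is a local optimum of the network. By Theorem~\ref{thm:net}, its root states form a local optimum of $f$. We map each tour that encodes an assignment without $*$ to its root states, and every other tour to $0^n$. This is a PLS-reduction from \textsc{Flip}, so the theorem follows from Theorem~\ref{thm:flip}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A local optimum for a neighborhood that contains all 2-opt moves is 2-optimal, and $\mathbb R^3$ embeds isometrically into $\mathbb R^d$. Together with Observation~\ref{obs:pls}, this proves the Euclidean statements.

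For metric and general instances with integer weights, multiply all distances by $2^{\mathrm{poly}}$ and round them up. This preserves the triangle inequality. Every improving 2-opt move has a moderate gain and so remains improving. Hence every 2-optimal tour of the rounded instance is 2-optimal for the Euclidean one.
\end{proof}

\section*{AI methodology}
The results and the text of this paper were produced by an AI system. The proofs use no computer calculations and have not been machine-checked.

\end{document}
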